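# The maximum of a branching random walk: tightness and convergence in law under minimal assumptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the maximum of a supercritical branching random walk is tight around its median whenever it grows at most linearly. If the mean number of children is finite, then, outside one classical degenerate case, the recentred maximum converges to a randomly shifted Gumbel law, with the natural modification on a lattice. We assume no variance, $L\log L$ or tail regularity condition. The theorem therefore applies when the derivative martingale has limit zero, and when there is no derivative martingale. We also obtain the Seneta–Heyde norming at criticality, the freezing of the partition function, and convergence of the maximum of branching Lévy processes. The main tool is a ratio limit theorem for the nonlinear FKPP recursion, proved by an entropy argument along a spine.

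## 1. Introduction

### 1.1 Setting

Start with one particle at $0$. Each particle independently has children whose displacements form a copy of a random real sequence $(\xi_i)_{1\le i\le N}$, where $N\in\{0,1,\dots,\infty\}$. The joint law of $N$ and the $\xi_i$ is arbitrary, except that $\mathbb EN>1$.

Write $S_v$ for the position of particle $v$, $|v|$ for its generation and $N_n$ for the size of generation $n$. Let $q>0$ be the survival probability and $\mathbb P^*$ the law conditioned on survival. Put
$$M_n=\sup_{|v|=n}S_v,\qquad \kappa(\theta)=\log\mathbb E\sum_i e^{\theta\xi_i},\qquad c=\inf_{\theta>0}\frac{\kappa(\theta)}\theta,\qquad b=\operatorname{ess\,sup}M_1 ,$$
with $\sup\emptyset=-\infty$. Let $\mu_n$ be a median of $M_n$ under $\mathbb P^*$.

The Hammersley–Kingman–Biggins theorem [27, Theorem 1.3] says that if $c<\infty$, then $M_n/n\to c$ $\mathbb P^*$-a.s. The problem of the finer behaviour of $M_n$ goes back to Hammersley [20]; see also [4, 13]. Is $M_n-\mu_n$ tight, and does it converge in law? For branching Brownian motion both answers are yes [22, 11, 23].

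### 1.2 Previous results

**Tightness** was proved by Dekking and Host [17] for displacements bounded above, and by Addario-Berry and Reed [1] under exponential moment and offspring conditions. Bramson and Zeitouni [13] proved it for independent steps with $\mathbb EN^{1+\varepsilon}<\infty$ and a step tail satisfying $\bar G(x+y)\le e^{-\varepsilon y}\bar G(x)$ for $x\ge0$ and large $y$.

**Convergence** was proved for log-concave step densities by Lui [24] and Bachmann [6]. The main general result is Aïdékon's [2]. After an affine change of the displacements, it assumes that the walk is non-lattice and that
$$\mathbb E\sum e^{\xi_i}=1,\quad \mathbb E\sum\xi_ie^{\xi_i}=0,\quad \mathbb E\sum\xi_i^2e^{\xi_i}<\infty,\quad \mathbb E\big[X\log_+^2X+\tilde X\log_+\tilde X\big]<\infty ,$$
where $X=\sum e^{\xi_i}$ and $\tilde X=\sum(\xi_i)_-e^{\xi_i}$. Then $M_n+\frac32\log n$ converges to a Gumbel law shifted by the logarithm of the derivative martingale limit. Bramson, Ding and Zeitouni [12] gave another proof for independent steps and indicated the changes needed on a lattice.

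When the second normalisation cannot be achieved, convergence is known for particular tails of the exponentially tilted step law, under further conditions. Barral, Hu and Madaule [7] treat regularly varying tails, and Chen and Hou [15] treat stretched exponential tails.

Shi and Watson [28] proved a spine decomposition and the convergence of the derivative martingale for compensated fragmentations, with a view to the largest fragment and FKPP travelling waves; see also [16]. The route through the derivative martingale has a known limit. Given finite variance, Aïdékon's last condition is necessary for the martingale limit to be nonzero (Chen [14]). Mallein and Shi [26] proved the analogue for branching Lévy processes.

### 1.3 New results

**Theorem 1 (tightness).**

(a) If $c<\infty$ or $b<\infty$, then $(M_n-\mu_n)$ is tight under $\mathbb P^*$.

(b) Otherwise $M_n/n\to\infty$ in $\mathbb P^*$-probability. If moreover $N<\infty$ a.s., no deterministic centring makes $(M_n)$ tight under $\mathbb P^*$.

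So for finite families, *the recentred maximum is tight if and only if its speed is finite.*

For convergence we assume:

> **(H)** $c=\kappa(\lambda)/\lambda<\infty$ for some $\lambda\in(0,\infty)$, and $\kappa(\theta)<\infty$ for some $\theta\in[0,\lambda)$.

The function $\kappa(\theta)/\theta$ is lower semicontinuous, tends to $\infty$ at $0$, and has lower limit at least $b$ at $\infty$. Hence its infimum is attained whenever $c<b$. If $\mathbb EN<\infty$ and $b<\infty$, then $\kappa(\theta)-b\theta\to\log\mathbb E\#\{i:\xi_i=b\}$ as $\theta\to\infty$. It follows that:

*If $\mathbb EN<\infty$ and $c<\infty$, then (H) holds unless $b<\infty$ and $\mathbb E\#\{i:\xi_i=b\}\ge1$.*

The excluded case is the degenerate one studied in [10, 17], where the maximum behaves differently.

The walk is *lattice* if a.s. all $\xi_i$ lie in a fixed set $a+h\mathbb Z$. We then take $h$ maximal and put $L_n=an+h\mathbb Z$ for $n\in\mathbb Z$. Otherwise we put $L_n=\mathbb R$.

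**Theorem 2 (convergence).** Assume (H). There is a finite random variable $Z\ge0$, a function of the walk, which is positive exactly on survival and satisfies
$$Z=\sum_{|v|=r}e^{\lambda(S_v-cr)}Z_v\quad\text{a.s. for all } r.\tag{1}$$
Here $Z_v$ is the same function of the subtree at $v$. There are constants $m_n$ with $m_{n+1}-m_n\to c$ such that, for every integrable function $Y$ of the walk,
$$\sup_{x\in L_n}\Big|\,\mathbb E[Y;\,M_n\le x]-\mathbb E\big[Y\exp(-Ze^{-\lambda(x-m_n)})\big]\Big|\longrightarrow0 .$$
For each $\theta\in(0,\lambda)$ there is $C$ such that $\mathbb P(M_n>m_n+x)\le Ce^{-\theta x}$ for all $n$ and $x$.

In the non-lattice case, $M_n-m_n$ thus converges in law under $\mathbb P^*$ to $\lambda^{-1}(\log Z+\mathcal G)$, where $\mathcal G$ is an independent standard Gumbel variable. The limiting distribution function is continuous and strictly increasing, so $M_n-\mu_n$ converges too.

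The solution of (1) is unique up to a constant factor [5]. So $Z$ is a multiple of the additive or derivative martingale limit whenever that limit is a nonzero solution of (1).

**Theorem 3 (partition functions).** Assume (H).

(a) There are constants $c_n>0$ with $c_{n+1}/c_n\to1$ such that $c_n\sum_{|v|=n}e^{\lambda(S_v-cn)}\to Z$ in probability.

(b) If the walk is non-lattice and $\beta>\lambda$, there are constants $m_n^\beta$ such that $\sum_{|v|=n}e^{\beta(S_v-m_n^\beta)}$ converges in law, jointly with the walk, to $Z^{\beta/\lambda}\sigma$. Here $\sigma$ is independent of the walk and $\mathbb Ee^{-s\sigma}=\exp(-s^{\lambda/\beta})$.

Part (a) was known under Aïdékon's moment conditions [3] and for stable spines [9]. Part (b) was known under Aïdékon's conditions [25].

On a regular tree, apply (b) to the subtrees rooted in generation $r$. The Gibbs masses of these subtrees converge jointly in law to the normalised weights $(e^{\lambda S_v}Z_v)^{\beta/\lambda}\sigma_v$, where the $\sigma_v$ are independent copies of $\sigma$. This is the convergence of Gibbs measures conjectured in [7, Section 1].

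**Theorem 4 (continuous time).** Let $M_t$ be the maximum of a supercritical branching Lévy process [8], started from one particle at $0$, whose time-one skeleton has $c<\infty$. Then $M_t$ minus its median is tight under $\mathbb P^*$ as $t\to\infty$. If the skeleton is non-lattice and satisfies (H), there are constants $m_t$ such that
$$\mathbb P(M_t\le m_t+x)\to\mathbb E\exp(-Ze^{-\lambda x})\quad\text{uniformly in }x .$$

The tightness statement covers the logarithm of the largest fragment in every supercritical compensated fragmentation. For binary branching, the second statement is the Kolmogorov–Petrovskii–Piskunov theorem for $\partial_tu=\mathcal Lu+u(1-u)$ with Heaviside data, where $\mathcal L$ is a Lévy generator.

**Scope.** Walks with $\kappa=\infty$ on all of $[0,\lambda)$, which necessarily have $\mathbb EN=\infty$, are covered by Theorem 1 but not by Theorem 2. Some of them are covered by [2]. Also, we give no formula for $m_n$. In this generality the estimate $m_n=cn+o(n)$ admits no rate:

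**Proposition 5.** For every sequence $\varepsilon_n\to0$ there is a walk satisfying (H), with $\mathbb EN\le3$, such that $\mu_n\le cn-\varepsilon_nn$ for infinitely many $n$.

### 1.4 Method

We never compute the asymptotics of $u_n(x)=\mathbb P(M_n>x)$. We show instead that $u_{n+1}(x+c)/u_n(x)\to1$ near the front, with an adjustment on a lattice.

To do this, follow the ancestral line of the first particle, in lexicographic order, that ends above $x$. This line has entropy $o(n)$ relative to the usual spine. So there is a window of time in which it has almost no entropy, and in that window the ratio is close to $1$. A comparison inequality carries this conclusion back to the root. Tightness follows, and so does the fact that every limit point is a travelling wave. These waves were classified by Alsmeyer, Biggins and Meiners [5].

The choice of ancestral line is in the spirit of Geiger's construction [19] and of Bramson's use of the Feynman–Kac formula [11]. The entropy step is related to entropy proofs of the Liouville property [21]. Deducing tightness from a comparison of nearby times is the idea of [17].

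## 2. Preliminaries

For measurable $f:\mathbb R\to[0,1]$ define
$$Qf(x)=1-\mathbb E\prod_i\big(1-f(x-\xi_i)\big),\qquad\text{so that}\qquad Q^nf(x)=1-\mathbb E\prod_{|v|=n}\big(1-f(x-S_v)\big).$$
The operator $Q$ preserves order, commutes with translations, and maps nonincreasing functions to nonincreasing functions. Also $Q^n\mathbf 1_{(-\infty,0)}(x)=\mathbb P(M_n>x)$.

**Lemma 2.1.** For $\delta\in(0,1)$ there are $r\ge1$ and $B\ge0$ such that, for every nonincreasing $f$ and every $x$,
$$f(x)\ge\delta\ \Longrightarrow\ Q^rf(x-B)\ge q-\delta .$$

*Proof.* We have $Q^rf(x-B)\ge1-\mathbb E(1-\delta)^{\#\{|v|=r:\,S_v\ge-B\}}$. As $B\to\infty$ the right side tends to $1-\mathbb E(1-\delta)^{N_r}$. This tends to $q$ as $r\to\infty$, because $N_r\to\infty$ on survival. ∎

Suppose that $c$ is finite and attained at $\lambda$. Replacing $\xi_i$ by $\lambda(\xi_i-c)$, we may assume

> **(N)** $\kappa(1)=0$, and $\kappa(\theta)\ge0$ for all $\theta\ge0$.

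Under (N), $\pi=\mathbb E\sum_ie^{\xi_i}\delta_{\xi_i}$ is a probability measure. By induction on $k$, for $F\ge0$,
$$\mathbb E\sum_{|v|=k}F(S_v)=\int e^{-t}F(t)\,\pi^{*k}(dt).\tag{2}$$
The measure $\pi$ is not a point mass. Otherwise $\kappa$ would be affine, and $\kappa(0)>0=\kappa(1)$ would force $\kappa(2)<0$. So $\kappa$ is strictly convex where it is finite, and (N) gives
$$\kappa(\theta)>0\quad\text{for }0\le\theta<1.\tag{3}$$

From now on $a$, $h$ and $L_n$ refer to the normalised walk. In the non-lattice case we set $a=0$ and $h=1$, so that $an+h\mathbb Z\subset L_n$ in both cases. The set
$$\Gamma=\{(p,y):p\in\mathbb Z,\ y\in L_p\}$$
is a group.

Fix $\delta_0\in(0,\frac12]$. Let $\mathcal I$ be the class of nonincreasing $f:\mathbb R\to[0,1]$ such that
$$f(x)\le e^{-x}\ \text{ for all }x,\qquad f(-1/\delta_0)\ge\delta_0 .$$
It contains $\mathbf 1_{(-\infty,0)}$, and $x\mapsto1-\exp(-e^{-\beta x})$ for every $\beta\ge1$. For $f\in\mathcal I$ write
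$$u_n=Q^nf,\qquad g_n(x)=e^xu_n(x).$$
All constants and all thresholds for $n$ below are uniform over $f\in\mathcal I$.

Under (N),
$$g_n\le1,\qquad u_n\le\mathbb P(N_n>0)=q+o(1),\qquad u_n(-\varepsilon n)\to q\quad\text{for each }\varepsilon>0.\tag{4}$$
The first bound follows from (2) and a union bound, and the second is clear. For the third, note that $u_n(x)\ge\delta_0\mathbb P(M_n>x+1/\delta_0)$. Since $M_n/n\to0$ on survival, for fixed $r$ and large $n$ we have $u_{n-r}(-\varepsilon n/2)\ge\delta_0q/2$. Now apply Lemma 2.1 with arbitrarily small $\delta$.

## 3. A ratio limit theorem

**Proposition 3.1.** Assume (N). Let $(p,y)\in\Gamma$ and $\eta>0$. There are $\varepsilon>0$ and $n_0$ such that, whenever $f\in\mathcal I$, $n\ge n_0$ and $g_n(x)\ge e^{-\varepsilon n}$,
$$(1-\eta)\min(1,e^{-y})\le\frac{u_{n+p}(x+y)}{u_n(x)}\le(1+\eta)\max(1,e^{-y}).$$

We need an elementary fact about supports.

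**Lemma 3.2.** Let $(p,y)\in\Gamma$ and $\tau>0$. For $k>|p|$ put $\psi_k(t)=\pi^{*(k-p)}([t-y-\tau,\,t-y])$. Then $\pi^{*k}(\psi_k>0)\to1$ as $k\to\infty$.

*Proof.* Differences of points of $\operatorname{supp}\pi$ generate $h\mathbb Z$ in the lattice case, and a dense subgroup of $\mathbb R$ otherwise. So we can choose $s_1,\dots,s_r$ and $s'_1,\dots,s'_{r'}$ in $\operatorname{supp}\pi$, with $r-r'=p$, such that $\sum s_i-\sum s'_i$ equals $y$ in the lattice case and lies in $(y,y+\tau)$ otherwise.

Take $k$ independent samples from $\pi$, with sum $T$. With probability tending to $1$, some $r$ of them, with distinct indices, lie in prescribed small neighbourhoods of $s_1,\dots,s_r$. Replace these $r$ samples by $s'_1,\dots,s'_{r'}$. The new sum belongs to $\operatorname{supp}\pi^{*(k-p)}$. In the lattice case it equals $T-y$ and is an atom. Otherwise it lies in the open interval $(T-y-\tau,T-y)$. In both cases $\psi_k(T)>0$. ∎

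*Proof of Proposition 3.1.* Call a sequence of triples $(f,n,x)$ *subexponential* if $n\to\infty$ and $\log g_n(x)=o(n)$. It suffices to prove that, along every such sequence and for every $(p,y)\in\Gamma$,
$$\liminf\frac{u_{n+p}(x+y)}{u_n(x)}\ge\min(1,e^{-y}).\tag{5}$$
Indeed, (5) shows that $(f,n+p,x+y)$ is also subexponential. Applying (5) to that sequence with $(-p,-y)$ gives the matching upper bound. The uniform statement then follows by contradiction.

**Step 1: the spine.** For measurable $w:\mathbb R\to[0,1]$ define a positive linear operator by
$$K_wF(z)=\mathbb E\sum_iF(z-\xi_i)\prod_{i'<i}\big(1-w(z-\xi_{i'})\big).$$
Telescoping gives $Qw=K_ww$. If $w\le w'$, then $K_w\ge K_{w'}$ on nonnegative functions.

Fix $(f,n,x)$ with $u_n(x)>0$. Define a Markov chain $X_0=x,X_1,\dots,X_n$, with law $\mathbf P$, by
$$\mathbf E[F(X_{j+1})\mid X_j=z]=\frac{K_{u_{n-j-1}}(F\,u_{n-j-1})(z)}{u_{n-j}(z)} .$$
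These are probability kernels, and $u_{n-j}(X_j)>0$ a.s. By induction on $j$, for $F\ge0$,
$$u_n(x)\,\mathbf E\Big[\frac{F(X_j)}{u_{n-j}(X_j)}\Big]\le K_{u_{n-1}}K_{u_{n-2}}\cdots K_{u_{n-j}}F(x).\tag{6}$$

We draw two consequences. First, for every measurable $w:\mathbb R\to[0,1]$,
$$\frac{Q^jw(x)}{u_n(x)}\ge\mathbf E\Big[1\wedge\frac{w(X_j)}{u_{n-j}(X_j)}\Big].\tag{7}$$
To see this, take $F=w\wedge u_{n-j}$. Then $Q^iF\le u_{n-j+i}$, so
$$Q^{i+1}F=K_{Q^iF}Q^iF\ge K_{u_{n-j+i}}Q^iF .$$
Hence the right side of (6) is at most $Q^jF(x)\le Q^jw(x)$.

Second, put $G_j=g_{n-j}(X_j)\in(0,1]$. For $j+l\le n$ and every Borel set $D$, which may depend measurably on $X_j$,
$$\mathbf E\Big[\frac{G_j}{G_{j+l}}\,\mathbf 1_{\{X_j-X_{j+l}\in D\}}\ \Big|\ X_j\Big]\le\pi^{*l}(D).\tag{8}$$
For $j=0$, apply (6) at time $l$ with $F(z)=e^{x-z}\mathbf 1_D(x-z)$, bound each $K_w$ by $K_0$, and use (2). The general case follows from the Markov property.

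**Step 2: a window in which $G$ is almost constant.** By (8), $\mathbf E[G_j/G_{j+l}]\le1$. In particular $\mathbf E[1/G_j]<\infty$, so $J_j=\mathbf E\log G_j$ is finite. By Jensen's inequality,
$$\log g_n(x)=J_0\le J_1\le\dots\le J_n\le0 .$$

Now let $(f,n,x)$ run through a subexponential sequence, and fix $k>|p|$. By the pigeonhole principle there is a deterministic $j\le n-2k$, depending on the triple, such that
$$J_{j+2k}-J_j\le\frac{|J_0|}{\lfloor n/2k\rfloor}\longrightarrow0 .$$
For $1\le l\le2k$ let $R_l=G_j/G_{j+l}$. Then
$$\mathbf E[R_l-1-\log R_l]\le J_{j+l}-J_j\to0 ,$$
so $R_l\to1$ in probability. Since $\mathbf ER_l\le1$,
$$\mathbf E|R_l-1|\le2\,\mathbf E(1-R_l)_+\to0.\tag{9}$$

**Step 3: comparison inside the window.** Fix $\tau,\gamma>0$. Put $l=k-p$, so that $1\le l\le 2k$, and let
$$T=X_j-X_{j+k},\qquad D=\{t:\ g_{n-j-l}(X_j-t)\ge e^{-\tau}G_j\}.$$
The event $\{X_j-X_{j+l}\in D\}$ equals $\{R_l\le e^\tau\}$. So (8) and (9) give
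$$\mathbf E\,\pi^{*l}(D)\ge\mathbf E[R_l;\,R_l\le e^\tau]\to1 .$$
They also give $\mathbf P(\psi_k(T)\le\gamma)\le\pi^{*k}(\psi_k\le\gamma)+o(1)$. Therefore the event
$$\mathcal E=\{\psi_k(T)>\gamma,\ \ \pi^{*l}(D^c)\le\gamma,\ \ R_k\ge e^{-\tau}\}$$
satisfies $\liminf\mathbf P(\mathcal E)\ge\pi^{*k}(\psi_k>\gamma)$.

On $\mathcal E$, the interval $[T-y-\tau,T-y]$ has larger $\pi^{*l}$-measure than $D^c$. So it contains a point $t\in D$. For this point,
$$X_{j+k}+y\le X_j-t\le X_{j+k}+y+\tau .$$
By monotonicity, on $\mathcal E$,
$$u_{n-j-l}(X_{j+k}+y)\ge u_{n-j-l}(X_j-t)\ge e^{-X_{j+k}-y-2\tau}G_j\ge e^{-y-3\tau}\,u_{n-j-k}(X_{j+k}).$$

**Step 4: return to the root.** Apply (7) at time $j+k$ with $w=u_{n-j-l}(\cdot+y)$. Since $Q^{j+k}w(x)=u_{n+p}(x+y)$, we obtain
$$\liminf\frac{u_{n+p}(x+y)}{u_n(x)}\ge\min(1,e^{-y-3\tau})\;\pi^{*k}(\psi_k>\gamma).$$
Let $\gamma\downarrow0$, then $k\to\infty$ using Lemma 3.2, and finally $\tau\downarrow0$. This proves (5). ∎

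## 4. Tightness

**Lemma 4.1.** Assume (N). For every $\delta\in(0,q/2)$ there is $B\ge0$ such that, for all large $n$ and all $x$,
$$u_n(x)\ge\delta\ \Longrightarrow\ u_n(x-B)\ge q-2\delta.\tag{10}$$

*Proof.* Lemma 2.1 gives $r$ and $B_0$ such that $u_n(x)\ge\delta$ implies $u_{n+r}(x-B_0)\ge q-\delta$. Choose $y\le0$ with $(-r,y)\in\Gamma$. Take $\varepsilon$ from Proposition 3.1 for this pair and $\eta=\delta$. Put $B=B_0-y$.

If $x\le-\varepsilon n/2$, then (10) follows from (4). Otherwise $g_{n+r}(x-B_0)\ge e^{-\varepsilon(n+r)}$ for large $n$, and Proposition 3.1 gives
$$u_n(x-B)\ge(1-\delta)(q-\delta)\ge q-2\delta .\qquad∎$$

*Proof of Theorem 1(a).* Let $u_n(x)=\mathbb P(M_n>x)$. We first check (10).

- If $b<\infty$, then $M_{n+r}\le M_n+rb$, and (10) follows directly from Lemma 2.1.
- If $c<\infty=b$, then $c$ is attained. We normalise and use Lemma 4.1.

Uniformly in $x$,
$$0\le u_n(x)-q\,\mathbb P^*(M_n>x)\le\mathbb P(N_n>0)-q\to0.\tag{11}$$
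Thus $u_n(\mu_n-1)\ge q/2$ and $u_n(\mu_n)\le q/2+o(1)$. For $\delta<q/5$ and large $n$, (10) yields
$$u_n(\mu_n-1-B)\ge q-2\delta,\qquad u_n(\mu_n+B)<\delta .$$
Together with (11), this is tightness. ∎

*Proof of Theorem 1(b).* Here $b=\infty$ and $\kappa=\infty$ on $(0,\infty)$. Keep only the children with $i\le k$ and $|\xi_i|\le k$, and let $\kappa_k$ be the resulting cumulant. For large $k$ it is finite and continuous, and $\kappa_k\uparrow\kappa$.

Fix $C>0$. For some $k_0$ the truncated walk is supercritical and has, with positive probability, a displacement larger than $C+1$. Then $\kappa_{k_0}(\theta)\ge(C+1)\theta$ for all $\theta>0$ outside a compact subset of $(0,\infty)$. On that compact set the same inequality holds for $\kappa_k$ with $k$ large, by Dini's argument.

So some truncated walk has speed at least $C+1$, and $\liminf u_n(Cn)>0$. Lemma 2.1 then gives $u_n((C-1)n)\to q$. As $C$ is arbitrary, (11) shows that $M_n/n\to\infty$ in $\mathbb P^*$-probability.

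Suppose that $N<\infty$ a.s. and that $M_n-m_n$ is tight under $\mathbb P^*$. Then $m_n/n\to\infty$. For every $A>0$,
$$u_{n+1}(m_n+x)\le\mathbb P(N>A\text{ or }M_1>A)+A\,u_n(m_n+x-A).$$
Choose $A$, and then $x$, so that the right side is at most $q/2$ for large $n$. Then $\mathbb P^*(M_{n+1}>m_n+x)\le\frac12$. By tightness, $m_{n+1}-m_n$ is bounded above. This contradicts $m_n/n\to\infty$. ∎

## 5. A uniform bound on the right tail

**Lemma 5.1.** Assume (N). Let $\theta\in(0,1)$ and $\alpha\in(0,q)$. There is $C$ such that, for all large $n$ and all $x$,
$$u_n(x)\le\alpha\ \Longrightarrow\ u_n(x+t)\le Ce^{-\theta t}\quad\text{for all }t\in\mathbb R .$$

*Proof.* Choose $\eta\in(0,1)$ with $1-2\eta>\theta(1+\eta)$. By (3) there is a finite $s$ with $0<s\le\kappa(1-\eta)/\eta$. The Cramér rate function of $\pi$ at $-s$ is
$$I=\sup_{t\in\mathbb R}\big(ts-\kappa(1-t)\big).$$
For $t\le\eta$ the expression is at most $\eta s$, by (N). For $t\ge\eta$ it is at most $0$, since convexity gives $\kappa(1-t)\ge t\kappa(1-\eta)/\eta$. Hence $I\le\eta s$.

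Put $A=(1+\eta)sk$ and $\nu=\#\{|v|=k:S_v\ge-A\}$. The lower bound in Cramér's theorem holds for every law on $\mathbb R$ [18, Theorem 2.2.3]. With (2) it gives
$$\mathbb E\nu\ge e^{(1-\eta)sk}\,\pi^{*k}\big((-(1+\eta)sk,\,-(1-\eta)sk)\big)\ge e^{(1-2\eta)sk-o(k)} .$$
Fix $k$ so large that $\mathbb E\nu>2e^he^{\theta A}$.

By (2), $\mathbb E\nu\le e^A<\infty$. So $\Phi(w)=1-\mathbb E(1-w)^\nu$ is strictly increasing on $[0,1]$, with $\Phi'(0)=\mathbb E\nu$. Choose $w_0\in(0,1)$ such that $\Phi(w)\ge2e^he^{\theta A}w$ on $[0,w_0]$.

Apply Proposition 3.1 with $p=k$ and some $y\in L_k\cap[-h,0]$. By monotonicity, there is $\varepsilon>0$ such that $u_{n+k}(z)\le2e^hu_n(z)$ whenever $n$ is large and $g_n(z)\ge e^{-\varepsilon n}$. If also $u_n(z)\le w_0$, then
$$\Phi\big(u_n(z+A)\big)\le u_{n+k}(z)\le2e^hu_n(z)\le\Phi\big(e^{-\theta A}u_n(z)\big),$$
and therefore
$$u_n(z+A)\le e^{-\theta A}u_n(z).\tag{12}$$

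Now let $n$ be large and $u_n(x)\le\alpha$. By (4), $x\ge-\varepsilon n/2$. By Lemma 4.1, $u_n(x+B)\le w_0$ for a constant $B\ge0$. Put $z_i=x+B+iA$. We show by induction that $u_n(z_i)\le w_0e^{-\theta Ai}$.

If $g_n(z_i)\ge e^{-\varepsilon n}$, the induction step is (12). Otherwise
$$u_n(z_{i+1})\le u_n(z_i)\le e^{-\varepsilon n/2-iA}\le w_0e^{-\theta A(i+1)}$$
for $n$ large, uniformly in $i$. The lemma follows from monotonicity and $u_n\le1$. ∎

## 6. Identification of the limit

In this section we assume (H), normalised so that (N) holds. By convexity we can fix $\theta\in(0,1)$ with $\kappa(\theta)<\infty$. Then $\sum_{|v|=r}e^{\theta S_v}<\infty$ a.s. for every $r$. Since $|\prod(1-a_v)-\prod(1-a'_v)|\le\sum|a_v-a'_v|$ for numbers in $[0,1]$, dominated convergence gives, a.s.:

> **(D)** If $0\le a_v^{(k)}\le\min(1,Ce^{\theta S_v})$ and $a_v^{(k)}\to a_v$ for each $|v|=r$, then $\prod_{|v|=r}(1-a_v^{(k)})\to\prod_{|v|=r}(1-a_v)$.

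Let $\Lambda$ be the closed subgroup of $\mathbb R$ generated by $\operatorname{supp}\pi$. It is the closure of $\bigcup_pL_p$. We use the following result.

**Theorem A** (Alsmeyer, Biggins and Meiners [5, Theorems 2.2 and 6.2]). Under the assumptions of this section, suppose that some finite random variable $W\ge0$, not a.s. zero, satisfies
$$W\overset d=\sum_ie^{\xi_i}W_i,\tag{13}$$
where the $W_i$ are independent copies of $W$, independent of $(\xi_i)$. Then:

(i) There is a finite function $Z\ge0$ of the walk, not a.s. zero, satisfying (1). It is unique up to a constant factor.

(ii) Put $\phi(x)=1-\mathbb E\exp(-Ze^{-x})$. Let $U:\mathbb R\to[0,1]$ be nonincreasing, with $U=QU$ and $U(+\infty)=0$, and suppose it takes some value in $(0,1)$. Then $U(x)=\phi(x+\rho(x))$, where $\rho$ is constant on each coset of $\Lambda$.

In the notation of [5], $T_i=e^{\xi_i}$, $t=e^{-x}$ and $\alpha=1$. Their conditions (A1)–(A3) follow from (N) and (3), condition (A4b) is $\kappa(\theta)<\infty$, and (A5) is (13). The last is known to hold when $N<\infty$ a.s. [5, Proposition 2.1]. We verify it in general.

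**Lemma 6.1.** Equation (13) has a finite nonnegative solution that is not a.s. zero.

*Proof.* Take $f(x)=1-\exp(-e^{-x})$ and $W_n=\sum_{|v|=n}e^{S_v}$. Then $u_n(x)=1-\mathbb E\exp(-e^{-x}W_n)$. Since $W_n$ is a martingale, Jensen's inequality gives $u_{n+1}\le u_n$.

Choose $x_n$ with $u_n(x_n)=q/2$. By (4), $x_n=o(n)$. By Lemma 5.1, $e^{-x_n}W_n$ is tight. Pass to a subsequence along which it converges in law to some $W$, and put $U(y)=1-\mathbb E\exp(-We^{-y})$. Then $u_n(x_n+y)\to U(y)$. In particular $U(0)=q/2$, so $W$ is not a.s. zero and $U>0$.

By Lemma 5.1 and (D), $u_{n+1}(x_n+y)\to QU(y)$. Hence $QU\le U$.

For each $\tau>0$ there is $(p,y')\in\Gamma$ with $p\ge1$ and $0\le y'\le\tau$. In the lattice case this holds because the positive multiples of $a$ modulo $h$ either contain $0$ or are dense. By Proposition 3.1,
$$u_{n+1}(x_n+y)\ge u_{n+p}(x_n+y+y')\ge(e^{-\tau}-o(1))\,u_n(x_n+y).$$
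So $QU\ge U$. The identity $QU=U$ is (13) written in terms of Laplace transforms. ∎

Fix $Z$ and $\phi$ as in Theorem A. By (1), $Z=0$ on extinction, and $\mathbb P(Z=0)$ is a fixed point in $[0,1)$ of $s\mapsto\mathbb Es^N$. It therefore equals $1-q$, so $Z>0$ exactly on survival. Consequently $\phi$ is a decreasing homeomorphism from $\mathbb R$ onto $(0,q)$.

**Proposition 6.2.** Consider a sequence of triples $(f,n,x)$ with $f\in\mathcal I$, $n\to\infty$ and $u_n(x)\to\phi(z)$, where $z\in\mathbb R$. Then
$$u_{n+p}(x+y)\to\phi(z+y)\qquad\text{for all }(p,y)\in\Gamma .$$

*Proof.* By (4), $x=o(n)$. So the sequence is subexponential, and by Proposition 3.1 so are its translates by elements of $\Gamma$. Let $(p,y),(p',y')\in\Gamma$ with $y\le y'$. By the same proposition,
$$\text{all limit points of }\ \frac{u_{n+p'}(x+y')}{u_{n+p}(x+y)}\ \text{ lie in }[e^{-(y'-y)},1].\tag{14}$$

From any subsequence, extract a further one along which $u_{n+p}(x+y)$ converges on a countable dense subset of $\Gamma$. By (14) it then converges on all of $\Gamma$, and the limit depends only on $y$. Call it $U(y)$. Again by (14), $U$ is positive and nonincreasing, and $\log U$ is $1$-Lipschitz. Extend $U$ by continuity to $\Lambda$.

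For each $p$ choose $y_p\ge0$ in $L_p$. Since $U(y_p)\le\phi(z)<q$, Lemma 5.1 shows that eventually
$$u_{n+p}(x+t)\le C_pe^{-\theta t}\quad\text{for all }t .$$
Taking $p=0$ and using monotonicity, we get $U(t)\le Ce^{-\theta t}$ on $\Lambda$.

If $y\in L_p$, then a.s. $y-\xi_i\in L_{p-1}$ for all $i$. By (D) we may pass to the limit in
$$u_{n+p}(x+y)=Qu_{n+p-1}(x+y),$$
which gives $U(y)=QU(y)$. By continuity and (D), this identity extends to all $y\in\Lambda$.

If $\Lambda=d\mathbb Z$ is discrete, extend $U$ to $\mathbb R$ by $U(t)=U(d\lfloor t/d\rfloor)$. The extension still satisfies $U=QU$, because all $\xi_i$ lie in $d\mathbb Z$.

Theorem A now gives $U(y)=\phi(y+\rho)$ on $\Lambda$ for a constant $\rho$. Since $U(0)=\phi(z)$, we have $\rho=z$. So the limit does not depend on the subsequence. ∎

**Theorem 6.3.** There are numbers $m_n=m_n(f)$ such that, uniformly over $f\in\mathcal I$, we have $m_{n+1}-m_n\to0$ and, for every integrable function $Y$ of the walk,
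$$\sup_{x\in L_n}\Big|\,\mathbb E\Big[Y\prod_{|v|=n}\big(1-f(x-S_v)\big)\Big]-\mathbb E\big[Y\exp(-Ze^{-(x-m_n)})\big]\Big|\to0.\tag{15}$$
For each $\theta'\in(0,1)$ there is $C$ such that $u_n(m_n+t)\le Ce^{-\theta't}$ for all large $n$ and all $t$.

*Proof.* For large $n$, let $x_n$ be the smallest point of $an+h\mathbb Z$ at which $u_n\le q/2$. By (4) it exists and $x_n=o(n)$. Since $u_n(x_n-h)>q/2$, Proposition 3.1 gives $u_n(x_n)\ge e^{-h}q/3$ for large $n$. Define $m_n$ by
$$u_n(x_n)=\phi(x_n-m_n).$$
Then $x_n-m_n$ is bounded, and the tail bound follows from Lemma 5.1.

Fix $p\in\mathbb Z$. Every sequence of pairs $(f,n)$ with $n\to\infty$ has a subsequence along which $x_n-m_n$ converges to some $z$. Along it, Proposition 6.2 gives $u_{n+p}(x_n+y)\to\phi(z+y)$ for $y\in L_p$. This convergence is uniform on $L_p$, because the functions are monotone with values in $[0,q+o(1)]$, and $\phi$ is continuous with limits $q$ and $0$. Hence, uniformly in $f$,
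$$\sup_{x\in L_{n+p}}|u_{n+p}(x)-\phi(x-m_n)|\to0.\tag{16}$$

Take $x\in L_{n+1}$ within distance $h$ of $m_n$. Applying (16) with $(n,p)$ equal to $(n,1)$ and to $(n+1,0)$ gives $\phi(x-m_n)-\phi(x-m_{n+1})\to0$. So $m_{n+1}-m_n\to0$.

It remains to prove (15). Let $\mathcal F_r$ be the $\sigma$-field of the first $r$ generations. By approximation in $L^1$, we may assume that $Y$ is bounded and $\mathcal F_r$-measurable. It suffices to consider sequences $(f,n,x)$ with $x\in L_n$ and $x-m_n\to z\in[-\infty,\infty]$. Write
$$\Pi=\prod_{|v|=n}\big(1-f(x-S_v)\big),\qquad\Pi'=\exp(-Ze^{-(x-m_n)}).$$

If $z=+\infty$, then $\Pi$ and $\Pi'$ both tend to $1$ in $L^1$, by (16).

If $z=-\infty$, both are at least $\mathbf 1_{\{N_n=0\}}$ and have means tending to $1-q$. So both converge in $L^1$ to the indicator of extinction.

If $z$ is finite, then (16) with $p=-r$, the tail bound and (D) give, a.s.,
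$$\mathbb E[\Pi\mid\mathcal F_r]=\prod_{|v|=r}\big(1-u_{n-r}(x-S_v)\big)\to\prod_{|v|=r}\big(1-\phi(z-S_v)\big)=\mathbb E\big[\exp(-Ze^{-z})\mid\mathcal F_r\big].$$
The last equality is (1). Also $\Pi'\to\exp(-Ze^{-z})$ a.s.

In all three cases $\mathbb E[Y\Pi]-\mathbb E[Y\Pi']\to0$. ∎

## 7. Proofs of the remaining results

*Proof of Theorem 2.* Apply Theorem 6.3 to $f=\mathbf 1_{(-\infty,0)}$ and undo the normalisation. The centring becomes $cn+m_n(f)/\lambda$. For the finitely many small $n$, choose the centring arbitrarily. For them the tail bound follows from $u_n(x)\le\min(1,e^{-x})$, after enlarging $C$. ∎

*Proof of Theorem 3.* Normalise, and take $f(x)=1-\exp(-e^{-\beta x})$ with $\beta\ge1$. The product in (15) equals
$$\exp\Big(-e^{-\beta x}\sum_{|v|=n}e^{\beta S_v}\Big).$$

For (b) we have $L_n=\mathbb R$. So (15) says that, for all $s>0$ and all integrable $Y$,
$$\mathbb E\Big[Y\exp\Big(-s\sum_{|v|=n}e^{\beta(S_v-m_n)}\Big)\Big]\to\mathbb E\big[Y\exp(-Zs^{1/\beta})\big]=\mathbb E\big[Y\exp(-sZ^\beta\sigma)\big].$$
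This is the asserted joint convergence.

For (a) take $\beta=1$, let $x_n$ be as in the proof of Theorem 6.3, and let $W_n=\sum_{|v|=n}e^{S_v}$. From any subsequence extract one along which $x_n-m_n\to z$. Put
$$V_n=\exp(-e^{-x_n}W_n),\qquad V=\exp(-Ze^{-z}),\qquad\gamma=e^h>1 .$$
By (15) at $x_n$, $V_n\to V$ weakly in $L^\gamma$. By (15) at $x_n-h$, $\mathbb EV_n^\gamma\to\mathbb EV^\gamma$. Since $L^\gamma$ is uniformly convex, $V_n\to V$ in norm. Hence $e^{-m_n}W_n\to Z$ in probability, and we take $c_n=e^{-m_n}$. ∎

*Proof of Theorem 4.* Let $u_t(x)=\mathbb P(M_t>x)$, and let $Q$, $\kappa$ and $b$ refer to the time-one skeleton. We use three properties of the process:

- the branching property;
- the identity $\mathbb E\sum_ve^{\theta S_v(t)}=e^{t\kappa(\theta)}$;
- right-continuity at time $0$, which gives $u_t(-1)\to1$ as $t\downarrow0$.

The branching property gives
$$u_{n+s}=Q^nu_s,\qquad u_{s+t}(x+y)\ge u_s(x)u_t(y).$$
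It follows that $\inf_{0\le s\le1}u_s(-B)>0$ for some $B$.

If $c$ is attained, normalise. Then all the functions $u_s$ with $0\le s\le1$ lie in $\mathcal I$, for a suitable $\delta_0$. So Lemma 4.1 gives (10) for all large real times. If $c$ is not attained, then $b<\infty$, and (10) follows from Lemma 2.1 and $M_{t+r}\le M_t+rb$. In both cases tightness follows as in Theorem 1(a).

Under (H), apply Theorem 6.3 with $f=u_s$, and set $m_{n+s}=m_n(u_s)$ for $0\le s<1$. Uniformity over $\mathcal I$ gives convergence along all real times. Finally undo the normalisation. ∎

*Proof of Proposition 5.* Let $(d_k)_{k\ge1}$ be increasing, with $d_k\ge2^k$. Each particle has two children with displacement $0$. Independently for each $k$, it has one more child with displacement $d_k$, with probability $2^{-k}d_k^{-1}e^{-d_k}$. Then $q=1$, $\mathbb EN\le3$, and
$$e^{\kappa(\theta)}=2+\sum_k2^{-k}d_k^{-1}e^{(\theta-1)d_k}.$$
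On $(0,1]$ we have $\kappa'\le\frac12<\log2\le\kappa$, so $\kappa(\theta)/\theta$ has negative derivative there. On $(1,\infty)$ we have $\kappa=\infty$. Thus (H) holds with $\lambda=1$ and $c=\kappa(1)$.

Delete the children with displacement $d_l$ for $l>k$. The resulting cumulant $\kappa_k$ is finite everywhere, and $\kappa_k(\theta)/\theta$ has negative derivative at $1$. So this truncated walk has speed $\kappa_k(1)-2\Delta_k$, where $\Delta_k>0$ depends only on $d_1,\dots,d_k$.

We choose the $d_k$ inductively. Given $d_1,\dots,d_k$, take $n_k\ge k$ so large that $\varepsilon_{n_k}\le\Delta_k$ and that, with probability at least $0.9$, the truncated maximum at time $n_k$ is at most $(\kappa_k(1)-\Delta_k)n_k$. Then take $d_{k+1}$ so large that $3^{n_k}e^{-d_{k+1}}\le0.1$.

By a union bound, the full and truncated walks agree up to time $n_k$ with probability at least $0.9$. Since $\kappa_k(1)\le c$, we get $\mathbb P\big(M_{n_k}\le(c-\varepsilon_{n_k})n_k\big)\ge0.8$ for every $k$. ∎

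## References

1. L. Addario-Berry, B. Reed. Minima in branching random walks. *Ann. Probab.* 37 (2009).
2. E. Aïdékon. Convergence in law of the minimum of a branching random walk. *Ann. Probab.* 41 (2013).
3. E. Aïdékon, Z. Shi. The Seneta–Heyde scaling for the branching random walk. *Ann. Probab.* 42 (2014).
4. D. Aldous, A. Bandyopadhyay. A survey of max-type recursive distributional equations. *Ann. Appl. Probab.* 15 (2005).
5. G. Alsmeyer, J. D. Biggins, M. Meiners. The functional equation of the smoothing transform. *Ann. Probab.* 40 (2012), 2069–2105.
6. M. Bachmann. Limit theorems for the minimal position in a branching random walk with independent logconcave displacements. *Adv. Appl. Probab.* 32 (2000).
7. J. Barral, Y. Hu, T. Madaule. The minimum of a branching random walk outside the boundary case. arXiv:1406.6971.
8. J. Bertoin, B. Mallein. Infinitely ramified point measures and branching Lévy processes. *Ann. Probab.* 47 (2019).
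9. P. Boutaud, P. Maillard. Seneta–Heyde norming for branching random walks with α-stable spine. arXiv:2004.03393.
10. M. Bramson. Minimal displacement of branching random walk. *Z. Wahrsch. Verw. Gebiete* 45 (1978).
11. M. Bramson. Convergence of solutions of the Kolmogorov equation to travelling waves. *Mem. Amer. Math. Soc.* 44 (1983).
12. M. Bramson, J. Ding, O. Zeitouni. Convergence in law of the maximum of nonlattice branching random walk. arXiv:1404.3423.
13. M. Bramson, O. Zeitouni. Tightness for a family of recursion equations. *Ann. Probab.* 37 (2009), 615–653.
14. X. Chen. A necessary and sufficient condition for the nontrivial limit of the derivative martingale in a branching random walk. *Adv. Appl. Probab.* 47 (2015).
15. X. Chen, H. Hou. Minimum and extremal process for a branching random walk outside the boundary case. arXiv:2601.07129.
16. B. Dadoun. Asymptotics of self-similar growth-fragmentation processes. *Electron. J. Probab.* 22 (2017).
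17. F. M. Dekking, B. Host. Limit distributions for minimal displacement of branching random walks. *Probab. Theory Related Fields* 90 (1991).
18. A. Dembo, O. Zeitouni. *Large Deviations Techniques and Applications*, 2nd ed. Springer, 1998.
19. J. Geiger. Elementary new proofs of classical limit theorems for Galton–Watson processes. *J. Appl. Probab.* 36 (1999).
20. J. M. Hammersley. Postulates for subadditive processes. *Ann. Probab.* 2 (1974).
21. V. Kaimanovich, A. Vershik. Random walks on discrete groups: boundary and entropy. *Ann. Probab.* 11 (1983).
22. A. Kolmogorov, I. Petrovskii, N. Piskunov. Étude de l'équation de la diffusion avec croissance de la quantité de matière et son application à un problème biologique. *Bull. Univ. État Moscou A* 1 (1937).
23. S. Lalley, T. Sellke. A conditional limit theorem for the frontier of a branching Brownian motion. *Ann. Probab.* 15 (1987).
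24. R. Lui. A nonlinear integral operator arising from a model in population genetics, I. *SIAM J. Math. Anal.* 13 (1982).
25. T. Madaule. Convergence in law for the branching random walk seen from its tip. arXiv:1107.2543.
26. B. Mallein, Q. Shi. A necessary and sufficient condition for the convergence of the derivative martingale in a branching Lévy process. *Bernoulli* 29 (2023).
27. Z. Shi. *Branching Random Walks*. Lecture Notes in Math. 2151, Springer, 2015.
28. Q. Shi, A. R. Watson. Probability tilting of compensated fragmentations. arXiv:1707.00732.
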